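\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\DeclareMathOperator{\distor}{distor}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\spun}{spun}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\epsilon}{\varepsilon}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Knotted spheres with large distortion]{Knotted spheres in four-space can have arbitrarily large distortion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We settle the analogue in $\R^4$ of Gromov's question on the distortion of knots. Spun torus knots, and satellite $2$-knots of large winding number, have large distortion in every position. The reason is a gap theorem: if a surface in $\R^4$ has bounded genus and bounded distortion, then no non-abelian unitary representation of its group sends the meridian close to the identity. For spheres of dimension at least three, we show that the gap theorem is false, but that it holds with the bi-Lipschitz constant in place of the distortion.
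\end{abstract}

\maketitle

\section{Introduction}

The distortion of a submanifold of Euclidean space compares distances along the submanifold with distances through the ambient space. In 1983, Gromov asked whether every knot in $\R^3$ can be moved to a position of distortion less than $100$ \cite[p.~114]{Gro83}. Pardon showed in 2011 that the answer is no. In this paper, we take up the same question for knotted spheres of higher dimension, and answer it for spheres in $\R^4$.

We first recall the classical result. For a closed connected submanifold $\Sigma$ of Euclidean space, with intrinsic distance $d_\Sigma$, let
$$\distor(\Sigma)=\sup_{x\neq y\in\Sigma}\frac{d_\Sigma(x,y)}{|x-y|}.$$
The distortion of a knot type is the infimum of this quantity over its representatives.

\begin{theorem}[Pardon \cite{Par11}]\label{pardon}
The torus knot $T_{p,q}$ has distortion at least $\min\{p,q\}/160$. A cable of a nontrivial knot, with longitudinal coefficient $p$, has distortion at least $p/160$.
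\end{theorem}

An $n$-knot is an isotopy class of smooth oriented $n$-spheres in $\R^{n+2}$. From now on $n\geq 2$, and all submanifolds are smooth. The group of a knot is the fundamental group of its complement.

Both families in Theorem \ref{pardon} have counterparts one dimension up. Artin's spinning construction \cite{Art25} turns a classical knot $K$ into a $2$-knot $\spun(K)$ with the same group and meridian. An $n$-knot is a \emph{satellite} of $J$ with \emph{winding number} $w$ if it has a representative inside a tubular neighborhood $N\cong S^n\times D^2$ of $J$ whose class in $H_n(N)$ is $w[J]$. We prove:

\begin{theorem}\label{main}
There are $2$-knots of arbitrarily large distortion. More precisely:
\begin{enumerate}
\item For all coprime $p,q\geq 2$ and every $2$-knot $K$,
$$\distor(\spun(T_{p,q})\# K)\gtrsim (pq)^{1/10}.$$
\item If $J$ is a $2$-knot whose group is not cyclic, and $K$ is a satellite of $J$ with winding number $w$, then
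$$\distor(K)\gtrsim |w|^{1/10}.$$
\end{enumerate}
\end{theorem}

\begin{remark}
We write $A\lesssim B$ if $A\leq CB$ for a constant $C$ depending only on the dimension. In particular, the constants in Theorem \ref{main} do not depend on $K$ or $J$.
\end{remark}

Both parts come from one inequality, which involves the following isotopy invariant.

\begin{definition}
Let $\Sigma\subset\R^{n+2}$ be a closed connected oriented $n$-manifold with meridian $\mu$. The \emph{meridional gap} of $\Sigma$ is
$$\theta(\Sigma)=\inf_\rho\|\rho(\mu)-1\|,$$
where $\rho$ ranges over the unitary representations of $\pi_1(\R^{n+2}-\Sigma)$ with non-abelian image. The norm is the operator norm, and $\rho$ may be infinite-dimensional. If the group is abelian, then $\theta(\Sigma)=\infty$.
\end{definition}

\begin{theorem}\label{gap}
Let $\Sigma\subset\R^4$ be a closed connected oriented surface of genus $g$ and distortion $D$. Then
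$$\theta(\Sigma)\gtrsim \frac{1}{D^6(D^4+g)}.$$
\end{theorem}

\begin{remark}
Adding trivial handles to a surface changes neither its group nor its meridian. So in every genus there are isotopy classes of surfaces in $\R^4$ of arbitrarily large distortion.
\end{remark}

Dimension two is the last one in which these statements hold. The next theorem shows that Theorem \ref{main}(2) and Theorem \ref{gap} have no analogue for spheres of dimension $n\geq 3$.

\begin{theorem}\label{flexible}
Let $n\geq 3$ and let $J$ be an $n$-knot. There is a constant $C(J)$ such that, for every $w\geq 2$, some satellite of $J$ with winding number $w$ has distortion at most $C(J)$.
\end{theorem}

The distortion of a closed curve is also the bi-Lipschitz constant of its arclength parametrization. This suggests a second way to pose Gromov's question in higher dimensions, and we answer that version for every $n$.

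\begin{theorem}\label{bilip}
Let $n\geq 2$, and let $f:S^n\to\R^{n+2}$ be an embedding of the round sphere with
$$d_{S^n}(x,y)\leq |f(x)-f(y)|\leq L\,d_{S^n}(x,y)$$
for all $x,y$. Then $\theta(f(S^n))\gtrsim L^{-(n+2)}$. In particular, if $f(S^n)$ is a satellite with winding number $w$ of a knot with non-cyclic group, then $L\gtrsim |w|^{1/(n+2)}$.
\end{theorem}

We do not expect our exponents to be optimal. We also leave open whether $\distor$ is unbounded on $n$-knots for $n\geq 3$; see Section \ref{questions}.

\subsection{Distortion of curves and ideas in the proof of Theorem \ref{gap}}

Besides Theorem \ref{pardon}, large lower bounds for the distortion of classical knots have been obtained from hyperbolic branched covers \cite{GG12}, from bridge distance \cite{BCTT17}, and from the monodromy of torus knots \cite{Vas25b}. For surfaces in $\R^3$, see \cite{BSZ19}. We know of no earlier unbounded lower bound for $2$-knots.

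The arguments just listed begin with the same observation. A curve of distortion $D$ has length $\lesssim Dr$ in each ball of radius $r$, so most spheres meet it in $\lesssim D$ points. This observation is not available for surfaces. Distortion does not control area, so it does not control the links in which hyperplanes meet the surface.

Our proof has two steps. The first replaces the area bound with a bound on linking numbers. We approximate $\Sigma$ at each scale by a polyhedral cycle built from a Voronoi partition. The Voronoi cells are connected, so Euler's formula limits the number of points where three of them meet. This gives a Seifert chain whose multiplicity is bounded at every scale, however large the area of $\Sigma$ may be. Only this step requires $\Sigma$ to be a surface.

The second step is modeled on the Zassenhaus lemma \cite{Zas38}, which exploits the fact that a commutator of elements near the identity is much smaller than either element. Two nearby points of $\Sigma$ are joined by a short path in $\Sigma$. The meridians at these points are therefore conjugate by the holonomy of a short loop, and they differ by a commutator. We turn this into a contraction, whose iteration shows that all meridians have the same image. The tools are the partition of unity from Whitney's extension theorem and the radial gauge.

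\subsection{Motivation from the extrinsic systole}

In \cite{Vas25a}, Vasudevan proved that a highly twisted torus in $\R^3$ contains a non-contractible loop of small Euclidean diameter. That work was motivated by knot distortion. Its proof averages over translations of a lattice and then bounds the multiplicity of a filling chain. Our first step is also a multiplicity bound for a filling, and it also averages over translations, an idea that goes back to \cite{FF60}. The differences are that genus takes the place of area, and that all scales are treated together.

In \cite{Vas25b}, the distortion of a curve is split into a density of length and a measure of local connectedness. The quantities $\kappa$ and $D$ in Theorem \ref{variant} below play similar roles.

\section{A variant of Theorem \ref{gap}}

In this section, we state a version of Theorem \ref{gap} that is valid in all dimensions, and reduce Theorems \ref{main}, \ref{gap} and \ref{bilip} to it and to a linking inequality.

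Let $\Sigma\subset\R^{n+2}$ be a closed connected oriented $n$-manifold. Write $\Omega=\R^{n+2}-\Sigma$, and let $d(x)$ be the Euclidean distance from $x$ to $\Sigma$.

\begin{definition}
The \emph{linking density} $\kappa(\Sigma)$ is the least $\kappa$ such that
$$|\lk(\gamma,\Sigma)|\leq\kappa\int_\gamma\frac{ds}{d}$$
for all piecewise smooth loops $\gamma$ in $\Omega$.
\end{definition}

The integral is the quasihyperbolic length of $\gamma$ \cite{GP76}. A small meridian shows that $\kappa(\Sigma)\geq 1/(2\pi)$.

\begin{theorem}\label{variant}
If $\Sigma$ has distortion $D$ and linking density $\kappa$, then
$$\theta(\Sigma)\gtrsim\frac{1}{\kappa D^2}.$$
\end{theorem}

\begin{theorem}\label{linking}
If $\Sigma\subset\R^4$ is a surface of genus $g$ and distortion $D$, then
$$\kappa(\Sigma)\lesssim D^4(D^4+g).$$
\end{theorem}

Theorem \ref{gap} is the combination of these two statements.

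\subsection{Proof of Theorem \ref{main}}

Theorem \ref{gap} with $g=0$ gives $\distor(K)^{10}\gtrsim 1/\theta(K)$ for every $2$-knot $K$. So the two lemmas below complete the proof. The representations in the first are well known; see \cite{Kla91}.

\begin{lemma}
For coprime $p,q\geq 2$ and every $2$-knot $K$, we have $\theta(\spun(T_{p,q})\#K)\leq 2\pi/(pq)$.
\end{lemma}

\begin{proof}
The group of a connected sum maps onto the group of each summand, preserving the meridian. So it is enough to consider the group $\langle a,b\mid a^p=b^q\rangle$ of $T_{p,q}$, whose abelianization sends $a$, $b$ and $\mu$ to $q$, $p$ and $1$.

Let $\rho_s$ send $a$ and $b$ to rotations of $\R^3$ through $2\pi/p$ and $2\pi/q$, about axes that make an angle $s$. Since $\rho_s(a)^p=\rho_s(b)^q=1$, this is a representation into $SO(3)\subset U(3)$. It is non-abelian for $0<s<\pi/2$. As $s\to0$, the matrix $\rho_s(\mu)$ converges to a rotation through $2\pi/(pq)$.
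\end{proof}

\begin{lemma}\label{satellite}
Let $J$ be an $n$-knot with non-cyclic group, and let $K$ be a satellite of $J$ with winding number $w\neq 0$. Then $\theta(K)\leq\pi/|w|$.
\end{lemma}

\begin{proof}
Let $G$ be the group of $J$ and $\rho_0$ its regular representation on $\ell^2(G)$. The abelianization of $G$ is $\Z$, so $G$ is non-abelian. Let $N$ be the tubular neighborhood of $J$ that contains $K$. Since $n\geq 2$, the group $\pi_1(\partial N)$ is infinite cyclic, generated by a meridian $\mu_J$. Van Kampen's theorem gives
$$\pi_1(\R^{n+2}-K)=G*_{\langle\mu_J\rangle}\pi_1(N-K).$$

Apply the Borel function $e^{i\phi}\mapsto e^{i\phi/w}$, $\phi\in(-\pi,\pi]$, to the unitary operator $\rho_0(\mu_J)$. We get a unitary $u$ with $u^w=\rho_0(\mu_J)$ and $\|u-1\|\leq\pi/|w|$. Define $\rho=\rho_0$ on $G$, and $\rho(\gamma)=u^{\lk(\gamma,K)}$ on $\pi_1(N-K)$. The two definitions agree on $\mu_J$, because $\lk(\mu_J,K)=w$. The resulting representation is non-abelian and sends a meridian of $K$ to $u$.
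\end{proof}

\subsection{Proof of Theorem \ref{bilip}}

Let $\Sigma=f(S^n)$. Then $\distor(\Sigma)\leq L$. The preimage of a ball of radius $r$ has diameter at most $2r$, so $\Vol(\Sigma\cap B(x,r))\lesssim L^nr^n$. Summing over dyadic shells around a point $x\in\Omega$,
$$\int_\Sigma\frac{dy}{|x-y|^{n+1}}\lesssim \frac{L^n}{d(x)}.$$
Up to sign, $\lk(\gamma,\Sigma)$ is the degree of the map $\gamma\times\Sigma\to S^{n+1}$ given by $(x-y)/|x-y|$. The Jacobian of this map is at most $|x-y|^{-(n+1)}$. Hence $\kappa(\Sigma)\lesssim L^n$, and Theorem \ref{variant} gives $\theta(\Sigma)\gtrsim L^{-(n+2)}$. The last assertion follows from Lemma \ref{satellite}. \qed

\subsection{Roadmap to prove Theorems \ref{variant} and \ref{linking}}

In Section \ref{linking section}, we prove Theorem \ref{linking} by building a random $3$-chain bounded by $\Sigma$ and counting its intersections with a loop. In Section \ref{variant section}, we prove Theorem \ref{variant}. A representation gives a flat bundle over $\Omega$, and the logarithm of the meridian is a parallel endomorphism of this bundle near $\Sigma$. We extend it over $\Omega$ and improve the extension repeatedly, until it is parallel everywhere. The two sections are independent of each other.

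\section{A linking inequality for surfaces}\label{linking section}

Throughout this section, $\Sigma\subset\R^4$ is a surface of genus $g$ and distortion $D$, and
$$\Lambda=D^4(D^4+g).$$

\subsection{Cycles associated to Voronoi partitions}

Every closed Riemannian surface has arbitrarily fine geodesic triangulations whose angles are bounded below by a universal constant (see for instance \cite{CM90}). Choose such a triangulation of $\Sigma$ with edges of length at most $\eta$, where $\eta$ is small. Let $V$ be its vertex set, and let $d_V$ be the path metric of its $1$-skeleton.

A geodesic segment that crosses a triangle can be replaced by a path of comparable length in the boundary of the triangle. Therefore
$$|u-v|\leq d_V(u,v)\lesssim D|u-v|\qquad\text{for all }u,v\in V.$$
Call a subset of $V$ \emph{$r$-separated} if its points are at $d_V$-distance at least $r$ from each other. Comparing volumes in $\R^4$ gives:
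\begin{equation}\label{packing}
\text{an $r$-separated set has $\lesssim D^4$ points in any Euclidean ball of radius $100r$.}
\end{equation}

Fix a total order on $V$. For a nonempty set $S\subset V$, let $p_S(v)$ be the first among the points of $S$ that are $d_V$-nearest to $v$. If $p_S(v)=y$, then $p_S$ takes the value $y$ at every vertex of a shortest path from $v$ to $y$. So each \emph{cell} $p_S^{-1}(y)$ spans a connected subgraph.

\begin{definition}
The \emph{Voronoi cycle} of $S$ is
$$z(S)=\sum_{[a,b,c]}[p_S(a),p_S(b),p_S(c)].$$
The sum is over the positively oriented triangles of $\Sigma$. Each term is an oriented affine simplex in $\R^4$, and a simplex with a repeated vertex is zero.
\end{definition}

The chain $z(S)$ is the image of the fundamental cycle of $\Sigma$ under a simplicial map, so it is a cycle. It vanishes when $S$ is a single point. The next lemma, a standard use of Euler's formula, bounds its number of terms locally.

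\begin{lemma}\label{euler}
Let $A\subset S$. At most $2|A|+4g$ triangles of $\Sigma$ have their vertices sent by $p_S$ to three distinct points of $A$.
\end{lemma}

\begin{proof}
Suppose that there are $t\geq 1$ such triangles. Put a new vertex inside each of them, and join it to the three corners. Then contract a spanning tree of each cell $p_S^{-1}(y)$, $y\in A$. We obtain a simple bipartite graph embedded in $\Sigma$, with $3t$ edges and $t+|A|$ vertices. Each face has at least four sides, so Euler's formula gives
$$3t\leq 2(t+|A|)-4+4g.\qedhere$$
\end{proof}

\subsection{Fillings between consecutive scales}

Let $r_j=2^j\eta$, and choose $k\geq 1$ so that $r_k$ exceeds the $d_V$-diameter of $V$. Let $Y_k$ be a single vertex. For $j=k-1,\dots,0$, let $Y_j$ be a maximal $r_j$-separated set containing $Y_{j+1}$. Every vertex is within $d_V$-distance $r_j$ of $Y_j$. Put $z_j=z(Y_j)$, so that $z_k=0$.

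\begin{lemma}\label{filling}
For $0\leq j<k$, there is a $3$-chain $C_j$ with $\partial C_j=z_j-z_{j+1}$ such that the following holds. Each of $z_j$ and $C_j$ is a sum of oriented affine simplices with vertices in $Y_j$ and diameter at most $10r_j$. Counted with repetition, $\lesssim\Lambda$ of these simplices have a vertex in any given ball of radius $20r_j$.
\end{lemma}

\begin{proof}
The terms of $z_j$ have diameter at most $2r_j+\eta\leq 3r_j$. So the claim for $z_j$ follows from \eqref{packing} and Lemma \ref{euler}.

To construct $C_j$, pass from $Y_{j+1}$ to $Y_j$ by inserting one point at a time. Consider a single step, from $S$ to $S'=S\cup\{y\}$. Both $p_S$ and $p_{S'}$ move each vertex by at most $2r_j$, and they differ only at vertices $v$ with $p_{S'}(v)=y$. So if a triangle contributes different terms to $z(S)$ and $z(S')$, then all its vertices are within $3r_j$ of $y$. The vertices of both terms then lie in the closed ball $B(y,5r_j)$.

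By \eqref{packing}, this ball contains $\lesssim D^4$ points of $Y_j$. Applying Lemma \ref{euler} to $S$ and to $S'$, we see that the cycle $z(S')-z(S)$ is a sum of $\lesssim D^4+g$ triangles with vertices in $Y_j\cap B(y,5r_j)$. Its cone from $y$ is a sum of $\lesssim D^4+g$ tetrahedra in the same ball, and has boundary $z(S')-z(S)$.

Let $C_j$ be the sum of these cones over all the steps. By \eqref{packing}, only $\lesssim D^4$ of the cones meet a given ball of radius $20r_j$.
\end{proof}

\subsection{Proof of Theorem \ref{linking}}

Let $\gamma$ be a loop in $\Omega$, and take $\eta$ much smaller than the distance from $\gamma$ to $\Sigma$. Choose independent random vectors $v_0,\dots,v_{k-1}$, with $v_j$ uniform in $B(0,r_j)\subset\R^4$. Put $a_j=v_0+\dots+v_j$, so that $|a_j|\leq 2r_j$. We write $z^a$ for the translate of a chain $z$ by a vector $a$.

For $1\leq j<k$, let $\Pi_j$ be the $3$-chain swept out by $z_j$ as the translation moves linearly from $a_{j-1}$ to $a_j$. It is a sum of triangular prisms, one for each term of $z_j$. Orient it so that $\partial\Pi_j=z_j^{a_{j-1}}-z_j^{a_j}$, and define
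$$C=\sum_{j=0}^{k-1}C_j^{a_j}+\sum_{j=1}^{k-1}\Pi_j.$$
The boundaries telescope, and $z_k=0$, so $\partial C=z_0^{a_0}$.

The cycle $z_0^{a_0}$ is the image of $\Sigma$ under a map that moves points by $\lesssim\eta$. Hence it is homologous to $\Sigma$ in the complement of $\gamma$. Almost surely $\gamma$ is transverse to all the tetrahedra and prisms of $C$. Therefore $|\lk(\gamma,\Sigma)|$ is at most the expected total number of points in which $\gamma$ meets them.

Let $Q$ be a tetrahedron of $C_j^{a_j}$ or a prism of $\Pi_j$. Let $y\in Y_j$ be a vertex of the simplex from which $Q$ was made. Then $\Vol_3(Q)\lesssim r_j^3$, and $Q$ always lies in $B(y,12r_j)$. For a tetrahedron, condition on all the random vectors except $v_j$. For a prism, condition on all except $v_{j-1}$. In both cases, $Q$ becomes a fixed polytope translated by a random vector of density $\lesssim r_j^{-4}$.

For a fixed three-dimensional polytope $Q_0$ and a measurable subset $\gamma'$ of $\gamma$, the area formula gives
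$$\int_{\R^4}|\gamma'\cap(Q_0+v)|\,dv\leq\Vol_3(Q_0)\length(\gamma').$$
It follows that
$$\mathbb{E}|\gamma\cap Q|\lesssim r_j^{-1}\length(\gamma\cap B(y,12r_j)).$$
Fix $j$ and let $Q$ vary. By Lemma \ref{filling}, a point $x$ lies in $\lesssim\Lambda$ of the corresponding balls $B(y,12r_j)$. It lies in none of them unless $d(x)\leq 12r_j$. Summing over $Q$ and then over $j$,
$$|\lk(\gamma,\Sigma)|\lesssim\Lambda\int_\gamma\ \sum_{j:\,12r_j\geq d}r_j^{-1}\,ds\lesssim\Lambda\int_\gamma\frac{ds}{d}.$$
This proves Theorem \ref{linking}. \qed

\section{Proof of Theorem \ref{variant}}\label{variant section}

Let $\Sigma\subset\R^{n+2}$ have distortion $D$ and linking density $\kappa$. Let $\rho$ be a unitary representation of $\pi_1(\Omega)$ with
$$\epsilon=\|\rho(\mu)-1\|\leq\frac{c}{\kappa D^2},$$
where $c>0$ is a small constant depending only on $n$. We will show that the image of $\rho$ is cyclic. Since $\kappa D^2\geq 1/(2\pi)$, we may assume that $\epsilon\leq 1/2$.

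\subsection{The linking form}

We first express the bound on linking numbers as a pointwise bound.

\begin{lemma}\label{alpha}
There is a smooth closed real $1$-form $\alpha$ on $\Omega$ such that $|\alpha|\leq 2\kappa/d$, and $\int_\gamma\alpha=\lk(\gamma,\Sigma)$ for every loop $\gamma$.
\end{lemma}

\begin{proof}
Let $\alpha_0$ be any smooth closed form with these periods, and fix $x_0\in\Omega$. Define
$$u(x)=\inf_\sigma\int_\sigma\Big(\kappa\frac{ds}{d}-\alpha_0\Big),$$
where $\sigma$ ranges over paths in $\Omega$ from $x_0$ to $x$. The integral is nonnegative on loops, so $u$ is finite. For any path from $x$ to $x'$, the difference $u(x')-u(x)$ is at most the integral along that path. So $u$ is locally Lipschitz, and $|du+\alpha_0|\leq\kappa/d$ almost everywhere.

Mollify $u$ on the members of a locally finite cover, and patch with a partition of unity. If the mollifying radii are small enough, the resulting smooth function $\tilde u$ satisfies $|d\tilde u+\alpha_0|\leq 2\kappa/d$. Take $\alpha=d\tilde u+\alpha_0$.
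\end{proof}

\subsection{Extending the bundle across $\Sigma$}

Let $(E,\nabla)$ be the flat Hilbert bundle over $\Omega$ with holonomy $\rho$. We use the same symbol for the induced connection on the bundle $\End E$ of bounded operators. Smoothness and all norms on $\End E$ refer to the operator norm.

Let $U$ be a tubular neighborhood of $\Sigma$. For $x\in U-\Sigma$, let $h(x)$ be parallel transport around the normal circle through $x$, oriented to have linking number $1$ with $\Sigma$. These circles vary continuously with $x$ and $\nabla$ is flat, so $h$ is a parallel section of $\End E$. Moreover $\|h-1\|=\epsilon$. Hence the power series
$$m_\Sigma=\log h$$
defines a parallel skew-adjoint section over $U-\Sigma$, with $\|m_\Sigma\|\leq 2\epsilon$.

\begin{definition}
A smooth skew-adjoint section $m$ of $\End E$ over $\Omega$ is \emph{admissible} if $\|m\|\leq 2\epsilon$ everywhere, $m=m_\Sigma$ on some neighborhood of $\Sigma$, and
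$$e(m)=\sup_{x\in\Omega}\frac{\|\nabla m(x)\|}{d(x)}<\infty.$$
\end{definition}

Multiplying $m_\Sigma$ by a cutoff function gives an admissible section.

\begin{lemma}\label{extension}
Let $m$ be admissible, and let $\nabla'=\nabla+\alpha m$. Then $(E,\nabla')$ extends to a bundle with unitary connection over $\R^{n+2}$, whose curvature $F$ satisfies $\|F\|\lesssim\kappa\,e(m)$ everywhere. The section $m$ extends smoothly as well. It is $\nabla'$-parallel near $\Sigma$, and $\nabla'm=\nabla m$ on $\Omega$.
\end{lemma}

\begin{proof}
On $\End E$ we have $\nabla'=\nabla+\alpha[m,\cdot\,]$, so $\nabla'm=\nabla m$. Since $\nabla$ is flat, $d\alpha=0$ and $\alpha\wedge\alpha=0$, the curvature of $\nabla'$ on $\Omega$ is
$$F=-\alpha\wedge\nabla m.$$
Lemma \ref{alpha} gives $\|F\|\lesssim(\kappa/d)\cdot e(m)\,d=\kappa\,e(m)$.

Near $\Sigma$ we have $\nabla m=0$, so $\nabla'$ is flat there. Its holonomy around a small normal circle is $h\exp(-m_\Sigma)=1$. Thus, if $B$ is a small ball centered on $\Sigma$, then $\nabla'$-parallel frames trivialize $E$ over $B-\Sigma$. These trivializations extend the bundle and the connection across $\Sigma$. The section $m$ is constant in each of them, so it extends too.
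\end{proof}

We also need the standard estimate for the radial gauge (see \cite{Uhl82}). Suppose that a unitary connection over Euclidean space has curvature $\|F\|\leq f$. Trivialize the bundle by parallel transport along the rays from a point $y$. In this trivialization the connection form is
$$A_x(\xi)=\int_0^1tF_{y+t(x-y)}(x-y,\xi)\,dt,$$
and so
\begin{equation}\label{radial}
\|A_x\|\lesssim f\,|x-y|.
\end{equation}
Integrating this along a loop based at $y$, and using that parallel transport is unitary, we get
\begin{equation}\label{holonomy}
\|H-1\|\lesssim f\ell^2
\end{equation}
for the holonomy $H$ of any loop of length $\ell$.

\subsection{Improving an admissible section}

The following lemma is the contraction. The factor $\epsilon$ is gained because every error term in the proof is a commutator with an operator of norm at most $2\epsilon$.

\begin{lemma}\label{improve}
For every admissible $m$, there is an admissible $m'$ such that
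$$e(m')\lesssim\epsilon\kappa D^2\,e(m)\qquad\text{and}\qquad\|m'-m\|\leq 9\,e(m)\,d^2.$$
\end{lemma}

\begin{proof}
Write $e=e(m)$, and let $\nabla'$ be as in Lemma \ref{extension}. Take a Whitney partition of unity $\{\chi_i\}$ on $\Omega$ \cite[Chapter VI]{Ste70}. Thus the family is smooth and locally finite, each $\chi_i$ is supported in a ball $B_i=B(x_i,d(x_i)/2)$, and
$$\sum_i|d\chi_i|\lesssim 1/d.$$
Let $y_i$ be a point of $\Sigma$ nearest to $x_i$. Then $|x-y_i|\leq 3d(x)$ for all $x\in B_i$.

Let $m_i$ be the section obtained from $m(y_i)$ by $\nabla'$-parallel transport along the rays from $y_i$. It is smooth and skew-adjoint, and $\|m_i\|\leq 2\epsilon$. We make three estimates at a point $x\in B_i$, writing $d=d(x)$.

First, $\|\nabla'm\|\leq 3ed$ along the segment from $y_i$ to $x$. Integrating along this segment,
\begin{equation}\label{close}
\|m_i(x)-m(x)\|\leq 9ed^2.
\end{equation}

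Second, $m_i$ is constant in the radial gauge centered at $y_i$, so $\nabla'm_i=[A,m_i]$ in that gauge. By \eqref{radial} and Lemma \ref{extension},
\begin{equation}\label{derivative}
\|\nabla'm_i(x)\|\lesssim\epsilon\kappa ed.
\end{equation}

Third, suppose that $x$ also lies in $B_j$. Then $|y_i-y_j|\leq 6d$, so there is a path in $\Sigma$ from $y_i$ to $y_j$ of length at most $6Dd$. The section $m$ is $\nabla'$-parallel along this path. Consider the loop that goes straight from $x$ to $y_i$, follows the path to $y_j$, and returns straight to $x$. Its holonomy $H$ satisfies $m_j(x)=Hm_i(x)H^{-1}$, and its length is at most $12Dd$. By \eqref{holonomy},
\begin{equation}\label{overlap}
\|m_i(x)-m_j(x)\|\leq 2\|H-1\|\,\|m_i(x)\|\lesssim\epsilon\kappa eD^2d^2.
\end{equation}

Now define
$$m'=\sum_i\chi_im_i.$$
This section is smooth and skew-adjoint, and $\|m'\|\leq 2\epsilon$. Suppose that $m=m_\Sigma$ on $\{d<\delta\}$. Then $m$ is $\nabla'$-parallel there, so $m_i=m$ on $B_i\cap\{d<\delta/3\}$. Hence $m'=m_\Sigma$ near $\Sigma$. The bound on $\|m'-m\|$ follows from \eqref{close}.

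It remains to estimate $\nabla m'$. Fix $x\in\Omega$ and an index $j$ with $x\in B_j$. Since $\sum_id\chi_i=0$ and $[m,m']=[m,m'-m]$, we have
$$\nabla m'=\nabla'm'-\alpha[m,m']=\sum_i\chi_i\nabla'm_i+\sum_id\chi_i\,(m_i-m_j)-\alpha[m,m'-m]$$
at $x$. The first term is $\lesssim\epsilon\kappa ed$ by \eqref{derivative}. The second is $\lesssim\epsilon\kappa eD^2d$ by \eqref{overlap}. The third is $\lesssim(\kappa/d)\cdot\epsilon\cdot ed^2$ by Lemma \ref{alpha} and \eqref{close}. Dividing by $d$ gives the bound on $e(m')$.
\end{proof}

\subsection{End of the proof}

Choose $c$ so small that Lemma \ref{improve} gives $e(m')\leq e(m)/2$. Starting from any admissible $m^{(0)}$, we obtain admissible sections $m^{(k)}$ with
$$\|\nabla m^{(k)}\|\leq 2^{-k}e(m^{(0)})\,d,\qquad\|m^{(k+1)}-m^{(k)}\|\leq 9\cdot2^{-k}e(m^{(0)})\,d^2.$$
They converge locally uniformly on $\Omega$ to a $\nabla$-parallel section $m^{(\infty)}$, and
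$$\|m^{(\infty)}-m^{(0)}\|\leq 18\,e(m^{(0)})\,d^2.$$

On the connected set $U-\Sigma$, the section $m^{(\infty)}-m_\Sigma$ is parallel, so its norm is constant. By the last inequality, this norm tends to zero at $\Sigma$. Therefore $m^{(\infty)}=m_\Sigma$ on $U-\Sigma$, and $\exp m^{(\infty)}$ is a parallel extension of $h$ to all of $\Omega$.

A parallel endomorphism commutes with every holonomy. So $\rho(\mu)$ is central in the image of $\rho$. Since $\Sigma$ is connected, $\pi_1(\Omega)$ is generated by the conjugates of $\mu$. The image of $\rho$ is thus generated by $\rho(\mu)$, which proves Theorem \ref{variant}. \qed

\appendix

\section{Higher dimensions}

\subsection{Satellites of bounded distortion}

In this section, we prove Theorem \ref{flexible}. The idea is to stack $w$ parallel copies of $J$, and to join consecutive copies by double covers branched along unknotted $(n-2)$-spheres. When $n\geq3$, such a sphere can pass close to every point of $J$, and then there are shortcuts between the copies everywhere.

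Below, ``bounded'' means bounded by a constant depending only on $n$. Let $S$ be the round $n$-sphere of radius $R$, where $R\geq 10w$ is large. We will construct an $n$-sphere
$$P\subset S\times\{\zeta\in\C:|\zeta|<R\}$$
that has degree $w$ over $S$ and bounded distortion with respect to the product metric. This suffices. Indeed, we may rescale by $1/R$ and apply a fixed smooth parametrization $S^n\times D^2\to N$ of a closed tubular neighborhood of $J$. This parametrization is bi-Lipschitz, with a constant independent of $w$.

\begin{lemma}\label{snake}
There is an embedding $\Psi:[0,T]\times D^{n-1}\to S$, with $T\geq 3$, such that $\Psi$ and $\Psi^{-1}$ have bounded first and second derivatives, and every point of $S$ is at bounded distance from $\Psi([1,T-1]\times\{0\})$.
\end{lemma}

\begin{proof}
Take a maximal $1$-separated subset of $S$, and join its points when their distance is at most $2$. This graph is connected and has bounded degree. A depth-first walk on a spanning tree visits every point, and it has a bounded number of edges in each unit ball.

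Move the vertices of the walk one at a time, each by at most $1/10$, so that:
\begin{itemize}
\item the new vertex is at distance at least $c_1$ from all earlier edges;
\item the new edge makes an angle at least $c_1$ with the previous edge;
\item the new edge is at distance at least $c_2$ from all other earlier edges.
\end{itemize}
Only a bounded number of earlier edges are nearby, so the excluded positions for the new vertex have volume $\lesssim c_1^{n-1}+(c_2/c_1)^{n-2}$. Because $n\geq3$, a position remains if $c_2\ll c_1\ll 1$.

Round the corners at a fixed scale much smaller than $c_2$. The result is an embedded arc whose curvature and its derivatives are bounded, and whose normal injectivity radius is $\gtrsim1$. Let $\Psi$ be its normal exponential map, in a parallel frame of small fixed length.
\end{proof}

\subsubsection*{The branch loci}
On $\R^n$, put
$$\varphi(x)=1-\chi(x)+\tfrac12\chi(x)\big(|x|^2-\tfrac14+ix_n\big),$$
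where $0\leq\chi\leq1$ is a cutoff that equals $1$ on $\{|x|\leq 3/5\}$ and is supported in $\{|x|<9/10\}$. Then $|\varphi|\leq1$, and $0$ is a regular value of $\varphi$. The zero set is the round sphere $\{|x|=1/2,\ x_n=0\}$.

Choose an increasing diffeomorphism $\beta:[0,T]\to[-1,1]$ with bounded first and second derivatives, such that $|\beta|\leq1/4$ on $[1,T-1]$ and $\beta'\gtrsim1$ elsewhere. Choose $b_0=-b_1\in D^{n-1}$ with $|b_0|=1/2$. For $\nu\in\{0,1\}$, define $f_\nu:S\to\C$ by
$$f_\nu(\Psi(s,x'))=\varphi\big(\beta(s),4(x'-b_\nu)\big),$$
and by $f_\nu=1$ off the image of $\Psi$. Let $U_\nu\subset S$ be the closed ball where the argument of $\varphi$ has norm at most $9/10$. These functions have the following properties.

\begin{enumerate}
\item[(a)] We have $|f_\nu|\leq1$, and $f_\nu=1$ off $U_\nu$. The balls $U_0$ and $U_1$ are at distance $\gtrsim1$ from each other.
\item[(b)] The zero set of $f_\nu$ is an unknotted $(n-2)$-sphere in $U_\nu$. Each point $\Psi(s,0)$ with $s\in[1,T-1]$ lies outside $U_0\cup U_1$, and is joined to this zero set by a path of bounded length that avoids $U_{1-\nu}$.
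\item[(c)] The first and second derivatives of $f_\nu$ are bounded, and $df_\nu$ is uniformly surjective wherever $|f_\nu|$ is smaller than a fixed constant.
\end{enumerate}
For (b), use a segment in the disk $\{s\}\times D^{n-1}$. The last claim in (c) is clear where $\beta'\gtrsim1$. Elsewhere $|x_1|\leq1/4$ in the argument of $\varphi$. At such points near the zero set, $x_2^2+\dots+x_{n-1}^2\gtrsim1$, so the derivatives in $x_2,\dots,x_n$ already span $\C$ uniformly. Both (b) and (c) use that $n\geq3$.

\subsubsection*{The sphere}
Over $S-U_{1-\nu}$, define $P$ to be the union of the sets
\begin{equation}\label{pair}
\{(z,\zeta):(\zeta-2j-1)^2=f_\nu(z)\},\qquad 1\leq j<w,\quad j\equiv\nu \pmod 2,
\end{equation}
together with the sheets $\{\zeta=2i\}$ for those $i\in\{1,\dots,w\}$ that belong to none of the corresponding pairs $\{j,j+1\}$. Over $S-(U_0\cup U_1)$, both descriptions give the $w$ sheets $\zeta=2,4,\dots,2w$. The set \eqref{pair} lies in $\{|\zeta-2j-1|\leq1\}$, so the sets in either description are at distance at least $2$ from each other. Thus $P$ is a closed smooth submanifold, and it is a branched cover of $S$ of degree $w$.

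Taken over all of $S$, each set \eqref{pair} is the double cover of $S$ branched along an unknotted sphere, and so is diffeomorphic to $S^n$. The manifold $P$ is the connected sum of these $w-1$ spheres, with consecutive ones glued along the sheet they share. Hence $P$ is diffeomorphic to $S^n$.

\subsubsection*{The distortion}
By (a), (c) and the implicit function theorem, $P$ is a Lipschitz graph at a uniform scale around each of its points. So there is $c_3\gtrsim1$ such that points of $P$ at distance $\ell\leq c_3$ are joined in $P$ by a path of length $\lesssim\ell$. A covering argument then shows that any connected subset of $P$ of bounded diameter has bounded $d_P$-diameter.

We claim that two points $(z,\zeta)$ and $(z',\zeta')$ of $P$ at bounded distance are at bounded $d_P$-distance. Join $z$ and $z'$ by paths of bounded length to a common point $z_0=\Psi(s,0)$, with $s\in[1,T-1]$. Lift these paths continuously to $P$, starting at the two given points. By (a), each path consists of a bounded number of subpaths that avoid $U_0$ or avoid $U_1$. Along such a subpath, the coordinate $\zeta$ changes by at most $2$. So the lifts have bounded diameter, and they end at points $(z_0,2i)$ and $(z_0,2i')$ with $|i-i'|$ bounded.

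Next, for any $1\leq j<w$, take the path in (b) with $\nu\equiv j$. Its lifts from $(z_0,2j)$ and $(z_0,2j+2)$ have bounded diameter, and they meet over the zero set of $f_\nu$. So the two given points lie in a connected subset of $P$ of bounded diameter, which proves the claim.

Finally, $P$ is at bounded Hausdorff distance from the geodesically convex set $S\times[2,2w]$. So two points of $P$ at distance $\ell\geq c_3$ are joined by a chain of $\lesssim\ell$ points of $P$, with consecutive points at bounded distance. By the claim, their $d_P$-distance is $\lesssim\ell$. This completes the proof of Theorem \ref{flexible}. \qed

\subsection{Two questions}\label{questions}

The loss in our exponent comes from both steps of the proof, and mostly from the count of tetrahedra in Lemma \ref{filling}.

\begin{question}
What is the largest $a$ such that $\distor(K)\gtrsim\theta(K)^{-a}$ for all $2$-knots $K$? What is the growth rate of $\distor(\spun(T_{p,q}))$?
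\end{question}

For $n\geq3$, take a knot $J$ with non-cyclic group in Theorem \ref{flexible}. The resulting spheres have bounded distortion, while their meridional gaps tend to zero by Lemma \ref{satellite}. By Theorem \ref{variant}, their linking densities are unbounded. So it is the linking inequality that fails in these dimensions, and a lower bound for distortion there would need a different invariant.

\begin{question}
Let $n\geq3$. Does every $n$-knot have a representative whose distortion is bounded in terms of $n$ alone?
\end{question}

\end{document}
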